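\documentclass{amsart}
\usepackage{amssymb,enumerate}

\theoremstyle{definition}
\newtheorem{ex}{Example}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CN}{\mathbb{C}^{N}}
\newcommand{\CNp}{\mathbb{C}^{N'}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ha}{{\hat\alpha}}
\newcommand{\pol}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\imag}{Im}
\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\inte}{int}

\begin{document}
\title[Isolated singularities of CR maps]{Isolated singularities of finitely smooth CR maps between real-analytic hypersurfaces of different dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

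\begin{abstract}
For every $k$ we construct a CR embedding of class $C^k$ between real-analytic strictly pseudoconvex hypersurfaces which is real-analytic except at exactly one point. The source can be any such germ. There is also a proper holomorphic embedding of the ball into a strictly convex real-analytic domain with the same boundary behaviour. Thus no fixed number of derivatives suffices for the reflection principle in positive codimension, or even for removing an isolated singularity.
\end{abstract}
\maketitle

\section{Introduction and statement of results}

Let $M\subset\CN$ and $M'\subset\CNp$ be real-analytic strictly pseudoconvex hypersurfaces, $2\le N\le N'$, and let $H\colon M\to M'$ be a CR map. This paper concerns two questions.
\begin{itemize}
\item Is there a fixed number of derivatives which forces $H$ to extend holomorphically?
\item If $H$ is finitely smooth and extends holomorphically on a dense open set, must it extend at the remaining points?
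\end{itemize}

For $N=N'$ continuity suffices, even for hypersurfaces which merely contain no complex curves \cite{DP}. For $N<N'$ the equations obtained by reflection can degenerate at special points. Lamel \cite{L} measured this by the \emph{degeneracy} of the map, and proved convergence and jet determination at points where it is constant. Forstneri\v c \cite{F} showed that a $C^\infty$ map extends holomorphically on a dense open subset of $M$, and class $C^{N'-N+1}$ is now known to be enough for this \cite{BX,M2}.

The problem is to understand the exceptional set. It is empty for $C^\infty$ maps if $N'<2N$ \cite{PS} or if $M'$ is algebraic \cite{MMZ}, and for $C^{N'-N+1}$ maps if $M'$ is a sphere \cite{M1}. For spheres much more is true: germs of holomorphic maps continue along all paths in $M$ \cite{MZ}. A continuous CR map of a connected $M$ into a sphere is therefore real-analytic everywhere or nowhere. The irregular continuous maps between spheres in \cite{Do,Ha} are of the second kind. We know of no published example of a non-analytic CR map of class $C^1$ between real-analytic strictly pseudoconvex hypersurfaces.

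We show that both questions have a negative answer, at every point of every source.

\begin{thm}\label{T:local}
Let $M\subset\CN$, $N\geq 2$, be a real-analytic hypersurface which is strictly pseudoconvex at $p_0$, and let $k\ge1$. After shrinking $M$ around $p_0$, there are a real-analytic strictly pseudoconvex hypersurface $M'\subset\CNp$ and a CR embedding $H\colon M\to M'$ such that
\begin{enumerate}[(i)]
\item $H$ is of class $C^k$;
\item $H$ extends holomorphically to a neighbourhood of $M\setminus\{p_0\}$;
\item $H$ is not of class $C^\infty$ in any neighbourhood of $p_0$.
\end{enumerate}
One can take $N'\le Ak^A$, where $A$ depends only on $N$.
\end{thm}

\begin{thm}\label{T:global}
Let $N\ge 2$ and $k\ge1$. There are a bounded strictly convex domain $\Omega'\subset\CNp$ with real-analytic boundary and a proper holomorphic embedding $H\colon\mathbb B^N\to\Omega'$ which is of class $C^k$ on the closed ball and extends holomorphically across every boundary point but one. At that point $H$ is not $C^\infty$. With $N'$ fixed, $\Omega'$ can be taken arbitrarily close to $\mathbb B^{N'}$ in the $C^\infty$ topology.
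\end{thm}

In particular, the dichotomy which holds for maps into spheres is destroyed by arbitrarily small real-analytic perturbations of the target.

Our maps are only finitely smooth, so they do not contradict the conjecture that $C^\infty$ maps extend everywhere (see \cite{PS}). Moreover, our $N'$ is larger than $k$, so the theorems do not decide whether $N'-N+1$ derivatives suffice for extension at every point of a hypersurface. For sources of codimension two, an elementary example shows that no bound in terms of the dimensions can suffice.

\begin{ex}
Let $\rho_j=|z_j|^2-\imag w_j$ and $M=\{\rho_1=\rho_2=0\}\subset\C^4$. Put
\[
q=w_1+w_2-iw_1w_2,\qquad \phi=(w_1+w_2+iw_1w_2,\ 2z_1w_2,\ 2z_2w_1)/q .
\]
On $M$ the function $q$ vanishes only at $0$, we have $|\phi|=1$, and $|q|\ge c|w_1|^2$ near $0$. For $K=2k+3$ the map $(z,w,w_1^K\phi)$ is therefore of class $C^k$ on $M$ and holomorphic near $M\setminus\{0\}$. It is not holomorphic at $0$. It takes $M$ into the hypersurface $\rho_1+\rho_2+\rho_1^2+|h|^2=|w_1|^{2K}$ of $\C^7$, which is strictly pseudoconvex at $0$.
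\end{ex}

The maps in Theorem~\ref{T:local} are transcendental. Their components resemble functions with infinitely many poles, which approach $p_0$ from the pseudoconcave side at doubly exponentially decreasing distances. The difficulty is to make such functions satisfy a convergent real-analytic relation. We let the poles depend on two parameters, in such a way that passing to a smaller scale amounts to a hyperbolic automorphism of the parameter torus. In Section~\ref{S:stein} we divide by this automorphism and find a Stein domain in the quotient. In Section~\ref{S:basic} we use its function theory to obtain the relation. The theorems are deduced in Section~\ref{S:proofs}.

Several ideas are borrowed. Dividing by a contraction to obstruct analytic continuation goes back to Burns and Shnider \cite{BS}. Quotients of a torus by a hyperbolic automorphism come from the theory of cusps \cite{Hi}. The passage from functions that match approximately to an analytic polyhedron is modelled on an argument in rigid geometry \cite{Lu,Te}. Tensor products of maps into spheres are used as in \cite{DA}.

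\section{A Stein manifold of parameters}\label{S:stein}

\subsection{Coordinates and wedges}
Let $T(\theta_1,\theta_2)=(\theta_1^2\theta_2,\theta_1\theta_2)$ act on $(\C^*)^2$, and let $e^\lambda=(3+\sqrt5)/2$. Choose nonzero real linear combinations $u,v$ of $\log|\theta_1|$ and $\log|\theta_2|$ with $u\circ T=e^\lambda u$ and $v\circ T=e^{-\lambda}v$. We let $T$ act, through $\theta$ alone, on
\[
X=\{x=(z,w,\theta)\in\C\times\C^*\times(\C^*)^2\colon |w|<1,\ u>0\}.
\]
On $X$ define
\[
b=-\log|w|,\quad \ell=\tfrac12\big(b+\sqrt{b^2+4u|v|}\,\big),\quad t=\log(\ell/u),\quad r=uv/\ell^2 .
\]
Then $u=\ell e^{-t}$, $v=\ell re^t$ and $b=\ell(1-|r|)$. The map $T$ preserves $\ell$ and $r$ and subtracts $\lambda$ from $t$. The point $(t,r)$ lies in the strip $\Sigma=\R\times[-1,1]$. For $K\subset\Sigma$ we write $x\in K$ if $(t,r)\in K$.

For an index $\alpha=(a,\sigma)\in\R\times\{\pm1\}$ write $\alpha+c=(a+c,\sigma)$ and $\ha=\alpha+\lambda/2$. Put
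\[
\mu_\alpha=e^au,\qquad L_\alpha=e^au+\sigma e^{-a}v,\qquad d_\alpha=(L_\alpha-b)/\ell .
\]
Thus $d_\alpha$ is a continuous function on $\Sigma$, and
\begin{equation}\label{E:d}
\begin{aligned}
d_\alpha&=(e^{a-t}-1)(1+|r|e^{t-a})&&\text{if }\sigma r\le0,\\
d_\alpha&\ge e^{a-t}-1+|r|&&\text{if }\sigma r\ge0 .
\end{aligned}
\end{equation}
We need the following wedges, rays and boxes in $\Sigma$:
\begin{gather*}
W_\alpha=\{d_\alpha\le0\le 2d_\ha-d_\alpha\},\qquad R_\alpha=\{d_\alpha=0\ge d_\ha\},\\
\Pi_\alpha(\kappa)=\{|t-a|\le\kappa,\ \sigma r\le\kappa\}.
\end{gather*}
For $K\subset\Sigma$, let $K_\alpha$ be the image of $K$ under $(t,r)\mapsto(t+a,\sigma r)$. The three families above are of this form.

\begin{lem}\label{L:geom}
\begin{enumerate}[(i)]
\item $W_\alpha$ is compact and contains the points with $\sigma r\le0$ and $a\le t\le a+\lambda/2$.
\item For some $t_0>1$ we have $R_\alpha\subset\{\sigma r>0,\ t\ge a+t_0\}$ and $W_\alpha\cap\{\sigma r\ge0\}\subset\{t\le a+t_0\}$.
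\item There are $\kappa\in(0,1/10)$ and compact sets $D^0\subset\inte D$ such that $D^0_\alpha$ is a neighbourhood of $W_\alpha$, $D_\alpha\cap R_\ha=\emptyset$, and no box $\Pi_\beta(\kappa)$ meets both $D_\alpha$ and $R_\ha$.
\end{enumerate}
\end{lem}

\begin{proof}
We may take $\alpha=(0,1)$. Let $q=e^{\lambda/2}=(1+\sqrt5)/2$. In terms of $u>0$, $v$ and $b\ge0$,
\[
W_\alpha=\{u+v\le b\le\sqrt5\,u+(\sqrt5-2)v\},\qquad R_\alpha=\{b=u+v,\ v\ge qu\}.
\]
On $W_\alpha$ we have $-10u\le v\le qu$, $b\le(1+q)u$ and $\ell\ge\max(u+v,\sqrt{u|v|})\ge u/2$. So $t$ is bounded there. The inclusion in (i) follows from \eqref{E:d}. Since $\ell$ increases with $b$ and $|v|$, (ii) holds if $e^{t_0}$ is the value of $\ell$ at $(u,v,b)=(1,q,1+q)$. This value exceeds $3$.

By (ii), $W_\alpha\cap R_\ha=\emptyset$. If $\Pi_\beta(0)$ meets $R_\ha$, then $\beta=(a',-1)$ with $a'\ge t_0+\lambda/2$, and by (ii) again $\Pi_\beta(0)$ misses $W_\alpha$. Now (iii) follows by compactness.
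\end{proof}

Fix a positive rational multiple $\kappa_1<\kappa/2$ of $\lambda$. By \eqref{E:d}, the inequalities
\begin{equation}\label{E:polygon}
d_{\alpha-\kappa_1}\le0,\qquad d_{(a+\kappa_1,1)}\ge0,\qquad d_{(a+\kappa_1,-1)}\ge0
\end{equation}
define a subset of $\Pi_\alpha(2\kappa_1)$, and they are strict on $\Pi_\alpha(0)$. Fix $\kappa_2\in(0,\kappa_1)$ such that they are strict on $\Pi_\alpha(\kappa_2)$, and then a positive rational multiple $\kappa_3<\kappa_2/6$ of $\lambda$. Let $\Gamma$ be the group generated by a power of $T$ so high that distinct $\Gamma$-translates of $D_\alpha$, and of $\Pi_\alpha(\kappa)$, are separated in $t$ by at least $1$.

\subsection{The domain}
Let $\delta>0$ be a small number of which $\lambda/2$, $\kappa_1$ and $\kappa_3$ are integer multiples. Put $\cI=\delta\Z\times\{\pm1\}$ and $\cJ=\kappa_3\Z\times\{\pm1\}\subset\cI$. After multiplying $u$ and $v$ by a large constant, we have $|\log|\theta_j||\le\delta^2(|u|+|v|)$, and there are Laurent monomials $s_\alpha(\theta)$, $\alpha\in\cI$, such that $s_{\alpha+\lambda}=s_\alpha\circ T$ and $S_\alpha=s_\alpha^2$ satisfies
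\begin{equation}\label{E:approx}
\big|\log|S_\alpha|+L_\alpha\big|\le\delta^2(e^a|u|+e^{-a}|v|).
\end{equation}
Indeed, it suffices to choose nearest lattice points for the finitely many $\alpha$ with $0\le a<\lambda$. We write $\theta_\alpha=\theta\circ T^{\lfloor a/\lambda\rfloor}$.

\emph{Conventions.} The letters $c,C$ denote positive constants which are independent of $\delta$ and of the parameters $\epsilon,n,m,\nu$ introduced later. We take $\delta$ small in terms of finitely many such constants. Constants implicit in $O(\cdot)$ may depend on everything but the point. Distances and derivatives at $x$ are measured in the coordinates $(z,w,\theta_\alpha)$ with $|a-t|\le C$. A different choice of $\alpha$ changes them by a factor $O(e^{C\ell})$.

For $\alpha\in\cI$ put
\begin{equation}\label{E:P}
P_\alpha=\frac{(w+iS_\ha)^2}{S_\alpha w}+i=\frac{w+iS_\alpha}{S_\alpha}+\frac{2iS_\ha}{S_\alpha}-\frac{S_\ha^2}{S_\alpha w},
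\end{equation}
\[
\pi_{\alpha,1}=\frac1{P_\alpha},\qquad \pi_{\alpha,2}=\frac z{s_\alpha P_\alpha},\qquad
\Delta_\alpha=\max\Big(1,\Big|\frac w{S_\alpha}\Big|,\Big|\frac{S_\ha^2}{S_\alpha w}\Big|\Big).
\]
Where $|t-a|\le C$, the quantities $\log|w/S_\alpha|$ and $\log\Delta_\alpha$ differ by at most $C\delta^2\ell$ from $\ell d_\alpha$ and $\ell\max(0,d_\alpha,d_\alpha-2d_\ha)$, respectively. The last maximum vanishes exactly on $W_\alpha$. Also $|P_\alpha|\le5\Delta_\alpha$.

For $0<\epsilon\le\delta$, and $b_0$ large in terms of $\delta$ and $\epsilon$, define
\[
\Omega(\epsilon,b_0)=\{x\in X\colon b>b_0,\ \ |\pi_{\alpha,j}|<e^{\epsilon\mu_\alpha}\text{ for } j=1,2 \text{ and all }\alpha\in\cI\text{ with }x\in D_\alpha\}.
\]
This set is open and $T$-invariant, and its fibres in $z$ are discs centred at $0$. The form of \eqref{E:P} is chosen so that the zeros of $P_\alpha$, as they leave $W_\alpha$, stay inside the region already removed on account of $P_\ha$. This is why imposing the condition only on $D_\alpha$ does not destroy pseudoconvexity.

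We call $(x,x')$ a \emph{pair} if $\theta'=\bar\theta$ and $w-\bar w'=2iz\bar z'$. The pairs form a complex manifold with coordinates $(z,\bar z',w,\theta)$. A point $x$ is \emph{real} if $(x,x)$ is a pair, that is, if $\theta$ is real and $\imag w=|z|^2$. For a vector function $Y$ we define a function on pairs by
\[
\pol{Y}=\sum_j Y_j(x)\overline{Y_j(x')} .
\]
A rational $Y$ is a \emph{unit vector} if $\pol Y=1$. It suffices to check this at real points. Tensor products of unit vectors are unit vectors. Direct computation shows that the following are unit vectors, where $\Theta$ is any Laurent monomial in $\theta$:
\begin{gather}
(w,\ S_\alpha,\ \sqrt2\,zs_\alpha)/(w+iS_\alpha),\label{E:unit1}\\
\Big(P_\alpha-i,\ 1,\ \frac{\sqrt2\,z}{s_\alpha},\ \frac{\sqrt2\,zS_\ha}{s_\alpha w},\ \frac{2s_\ha}{s_\alpha}\Big)\Big/P_\alpha,\label{E:unit2}\\
(1,\ \Theta)/(1+i\Theta).\label{E:unit3}
\end{gather}
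At real points $\imag P_\alpha\ge1$ and $|\pi_{\alpha,j}|\le1$. Hence $\Omega(\epsilon,b_0)$ contains all real points of $X$ with $b>b_0$.

\begin{lem}\label{L:est}
Let $K\subset\Sigma$ be a compact set independent of $\delta$. For small $\delta$ the following hold in $\Omega(\delta,b_0)$.
\begin{enumerate}[(i)]
\item $|z|\le|w|^{1/2}e^{C\delta\ell}$.
\item If $K_\alpha\cap R_\alpha=\emptyset$, then $|w+iS_\alpha|\ge\max(|w|,|S_\alpha|)e^{-C\delta\ell}$ on $K_\alpha$.
\item If $K_\alpha\cap R_\ha=\emptyset$, then $|P_\alpha|\ge\Delta_\alpha e^{-C\delta\ell}$ on $K_\alpha$, and the entries of \eqref{E:unit2} are at most $e^{C\delta\ell}$ there. If in addition $K_\alpha\cap W_\alpha=\emptyset$, then $|\pi_{\alpha,j}|\le e^{-c\ell}$ on $K_\alpha$.
\item For a pair of points of $\Omega(\delta,b_0)$ we have $|t-t'|=|\log(\ell/\ell')|\le C\delta$.
\item The polydisc of radius $e^{-C\ell}$ about a point of $\Omega(\epsilon/2,b_0+1)$ lies in $\Omega(\epsilon,b_0)$.
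\end{enumerate}
\end{lem}

\begin{proof}
(i) Choose $\alpha\in\cI$ with $\sigma r\le0$ and $t-\delta<a\le t$. Then $x\in W_\alpha$ and $|d_\alpha|\le C\delta$. So $|P_\alpha|$ and $|s_\alpha|/|w|^{1/2}$ are at most $e^{C\delta\ell}$, and the bound on $\pi_{\alpha,2}$ gives the claim.

(ii) A point of $K_\alpha$ with $d_\alpha=0$ has $d_\ha>0$ and lies in $W_\alpha$. By compactness there is $c>0$ such that at each point of $K_\alpha$ either $|d_\alpha|\ge c$, or $d_\ha\ge2c$ and the point lies in $D_\alpha$. If $|d_\alpha|\ge c$, one of $w$ and $S_\alpha$ dominates the other. Otherwise the last two terms in \eqref{E:P} are at most $e^{-c\ell/2}$, while $|P_\alpha|\ge e^{-C\delta\ell}$ by the definition of $\Omega$. Hence $|w+iS_\alpha|\ge|S_\alpha|e^{-2C\delta\ell}$, which implies (ii).

(iii) Suppose that $\Delta_\alpha\ge e^{C'\delta\ell}$ for a large constant $C'$. Then (ii), applied to $\ha$, gives $|P_\alpha-i|\ge\Delta_\alpha e^{-2C\delta\ell}\ge2$. If $\Delta_\alpha<e^{C'\delta\ell}$, the point lies in $D_\alpha$ because $\delta$ is small, and so $|P_\alpha|\ge e^{-C\delta\ell}$. This proves the first claim. The others follow from (i), since $|S_\ha/S_\alpha|\le\Delta_\alpha$ and $|\pi_{\alpha,j}|\le\Delta_\alpha^{-1/2}e^{C\delta\ell}$.

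(iv) By (i), $|w-\bar w'|\le2|ww'|^{1/2}e^{C\delta(\ell+\ell')}$, whence $|b-b'|\le C\delta(\ell+\ell')$. The two points have the same $u$ and $v$, so $|\ell-\ell'|\le|b-b'|$.

(v) If the polydisc meets $D_\alpha$, then $|\pi_{\alpha,j}|\le e^{\epsilon\mu_\alpha/2}$ at its centre. This holds by definition if the centre is in $D_\alpha$, and by (iii) if it is not. The derivatives of $P_\alpha$ and $z/s_\alpha$ are $O(e^{C\ell})$, and the claim follows.
\end{proof}

\subsection{Periodic holomorphic functions}
In the next lemma $(K^0_\alpha,K_\alpha)$ stands for either $(D^0_\alpha,D_\alpha)$ or $(\Pi_\alpha(\kappa_2/2),\Pi_\alpha(\kappa_2))$. Let $\chi_\alpha$ be a smooth function of $(t-a,\sigma r)$ with values in $[0,1]$, equal to $1$ on $K^0_\alpha$ and supported in $\inte K_\alpha$. It is locally Lipschitz on $X$.

\begin{lem}\label{L:dbar}
Let $m\ge C$. Let $g$ be holomorphic near $\Omega(\epsilon,b_0)\cap K_\alpha$, homogeneous in $z$, and $O(e^{-m\ell})$ on $K_\alpha\setminus K^0_\alpha$. Then there is a $\Gamma$-invariant holomorphic function $[g]$ on $\Omega(\epsilon,b_0)$, homogeneous of the same degree in $z$, with
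\begin{equation}\label{E:per}
[g]=\sum_{\gamma\in\Gamma}(\chi_\alpha g)\circ\gamma+O(e^{-cm\ell})\quad\text{on }\Omega(\epsilon/2,b_0+1).
\end{equation}
\end{lem}

\begin{proof}
Write $\Omega=\Omega(\epsilon,b_0)$. Let $\eta>0$ be a small constant independent of $\delta$. Let $\varphi_\pm(x)$ be the regularized maximum \cite[I.5.18]{De}, over all $\beta\in\cI$ with $x\in D_\beta$, of the functions
\[
\pm\eta\mu_\beta-\log|P_\beta|+\log(1+|z|^2+|w|^2+|\theta_\beta|^2).
\]
The first two summands are pluriharmonic, and the third lies between $0$ and $C\delta\ell$. Every $x$ lies in some $W_\beta$, and then $|P_\beta|\le e^{C\delta\ell}$. On $D_\beta\setminus D^0_\beta$ we have $|P_\beta|\ge e^{c\ell}$ by Lemma~\ref{L:est}(iii). For small $\eta$, the function with index $\beta$ therefore does not contribute to the maximum on $D_\beta\setminus D^0_\beta$. So $\varphi_\pm$ are smooth and $T$-invariant, their Levi forms are bounded below by $e^{-C\ell}$, and for $\delta\ll\eta$
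\[
\varphi_+\ge c\ell,\qquad -C\ell\le\varphi_-\le-c\ell .
\]

Consider
\[
\varphi_++\frac1{b-b_0}+\max\Big\{1,\ \frac1{\epsilon\mu_\beta-\log|\pi_{\beta,j}|}\colon x\in D_\beta,\ j=1,2\Big\}.
\]
Here too the index $\beta$ does not contribute on $D_\beta\setminus D^0_\beta$. This function is thus continuous and strictly plurisubharmonic. It exhausts $\Omega/\Gamma$, because a bound on $\ell$ confines $x$ to a compact set modulo $\Gamma$. Hence $\Omega/\Gamma$ is Stein \cite{N}.

The form $dz\wedge dw\wedge d\theta_1\wedge d\theta_2/(w\theta_1\theta_2)$ is $T$-invariant and trivializes the canonical bundle. The corresponding volume of $\{\ell\le L\}$ in $\Omega/\Gamma$ is $O(e^{CL})$. Let $G$ be the sum in \eqref{E:per}, so that $\bar\partial G=O(e^{(C-m)\ell})$. We apply H\"ormander's estimate \cite[VIII.6.1]{De} with the K\"ahler form $i\partial\bar\partial\varphi_-$ and the weight $c'm\varphi_-$, where $c'$ is a small constant. It gives $g_1$ on $\Omega/\Gamma$ with $\bar\partial g_1=\bar\partial G$ and
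\[
\int|g_1|^2e^{-c'm\varphi_-}<\infty .
\]
On a polydisc of radius $\varrho$ in $\C^4$, the value of $|g_1|$ at the centre is at most $C\varrho^{-4}\|g_1\|_{L^2}+C\varrho\sup|\bar\partial g_1|$. By Lemma~\ref{L:est}(v), $g_1=O(e^{-cm\ell})$ on $\Omega(\epsilon/2,b_0+1)$. We take for $[g]$ the part of $G-g_1$ which has the required degree in $z$. It is obtained by averaging over rotations of $z$, which preserves the estimate.
\end{proof}

\section{The basic identity}\label{S:basic}

This section is devoted to the following statement about the hypersurface $\imag w=|z|^2$ in $\C^2$. The integer $k$ plays no role in it.

\begin{prop}[Basic identity]\label{P:basic}
There are a vector $\Psi=(\Psi_0,\dots,\Psi_s)$ of functions $\Psi_j=z^{e_j}\psi_j(w)$, a positive definite Hermitian form $\|\cdot\|^2$ on $\C^{s+1}$, and positive integers $A$ and $d$ with the following properties.
\begin{enumerate}[(i)]
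\item Each $\psi_j$ is holomorphic near a set $\{\imag w\ge0,\ 0<|w|<w_0\}$, and on this set $\psi_j^{(q)}=O(|w|^{-A(q+1)})$ for all $q\ge0$.
\item $\Psi_0=1$, $e_1=0$, and $\psi_1$ has no limit along any path in this set which tends to $0$.
\item For $\imag w=|z|^2$ and $0<|w|<w_0$, the vector $\Psi$ is bounded and
\begin{equation}\label{E:basic}
\|\Psi\|^2=1+\real\Big(w\sum_{j,l}\Psi_j\overline{\Psi_l}\,E_{jl}\big(z,w\Psi^{\otimes d}\big)\Big),
\end{equation}
where the $E_{jl}$ are complex-valued real-analytic functions near the origin.
\end{enumerate}
\end{prop}

We first construct periodic functions $U$ such that every sufficiently small periodic holomorphic function of a pair is a convergent series in suitable monomials in $z$, $w$, $U$ and their conjugates. We then complete $U$ to a vector of constant length, up to an error which is that small.

\subsection{Functions on analytic sets}
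The following standard fact will be used twice.

\begin{lem}\label{L:cond}
Let $V$ be a reduced analytic germ of pure dimension at $0\in\C^p$. Let $G$ be a holomorphic map such that $V\cap\{G=0\}$ is nowhere dense in $V$ and contains the singular set. Then there is an integer $m$ such that every holomorphic function $E$ on $V\setminus\{G=0\}$, defined near $0$ and satisfying $E=O(|G|^m)$, is the restriction of a convergent power series.
\end{lem}

\begin{proof}
Let $\widetilde{\mathcal O}$ be the normalization of $\mathcal O_{V,0}$, and let $I$ be the ideal generated in it by $G$. By the Nullstellensatz, some power of $I$ lies in the conductor. The function $E$ is bounded, so it belongs to $\widetilde{\mathcal O}$. The estimate places it in the integral closure of $I^m$ \cite{LT}. By Rees's theorem \cite{R}, this closure is contained in $I^{m-m'}$ for some $m'$ independent of $m$.
\end{proof}

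\subsection{The functions $U$ and their local expansions}
For $\alpha\in\cI$ let $\Theta_{\alpha,0}=S_{(a,1)}S_{(a,-1)}$ and $\Theta_{\alpha,j}=\Theta_{\alpha,0}\theta_{\alpha,j}$, $j=1,2$. Where $|t-a|\le C$ we have $e^{-C\ell}\le|\Theta_{\alpha,j}|\le e^{-c\ell}$. Let $n$ be a large integer. By Lemma~\ref{L:est}(iii) we can apply Lemma~\ref{L:dbar} on $\Omega(\delta,b_0)$, with $K_\alpha=D_\alpha$, to define
\[
f_{\alpha,j}=[\pi_{\alpha,j}^n]\quad(j=1,2),\qquad g_{\alpha,j}=[\Theta_{\alpha,j}\pi_{\alpha,1}^n]\quad(j=0,1,2).
\]
Here $\alpha$ runs through the finite set $\cI/\Gamma$. Let $U=(f,g)$ be the vector of all these functions.

\begin{lem}\label{L:local}
For $n$ large there are $\epsilon\le\delta/2$ and $b_1>b_0$ such that, for each $\beta\in\cJ$, the following hold on $\Omega(\epsilon,b_1)\cap\Pi_\beta(\kappa_2)$.
\begin{enumerate}[(i)]
\item $U$ is the sum of a rational map and a map $G\circ y$. Here $y$ is rational with values in a closed polydisc, and $G$ is holomorphic near that polydisc.
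\item There is a unit vector $Y_\beta=O(e^{C\ell})$, with entries homogeneous in $z$, such that for every $m\ge Cn$
\[
U=\Lambda_\beta(w)\,Y_\beta^{\otimes m}+O(e^{-cm\ell}),
\]
where $\Lambda_\beta$ is a bounded holomorphic matrix function on $|w|<e^{-b_1}$ depending on $m$.
\end{enumerate}
\end{lem}

\begin{proof}
It suffices to treat finitely many $\beta=(a,\sigma)$. Let $\cI_\beta$ be the finite set of $\alpha\in\cI$ for which $D_\alpha$ meets $\Pi_\beta(\kappa)$. By Lemma~\ref{L:geom}(iii), Lemma~\ref{L:est}(iii) applies on $\Pi_\beta(\kappa)$ to each $\alpha\in\cI_\beta$, with uniform constants. In particular $|\pi_{\alpha,j}|\le e^{-c\ell}$ on $\Pi_\beta(\kappa)\setminus D^0_\alpha$. On $\Omega(\delta/2,b_0+1)\cap\Pi_\beta(\kappa)$, each entry of $U$ is therefore a sum of functions $\pi_{\alpha,j}^n$ or $\Theta_{\alpha,j}\pi_{\alpha,1}^n$ with $\alpha\in\cI_\beta$, plus a holomorphic remainder which is $O(e^{-cn\ell})$.

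Let $y_0=\Theta_{\alpha,0}/(1+i\Theta_{\alpha,0})$ for one $\alpha\in\cI_\beta$. Let $p=\lceil C'/\delta\rceil$ with a large constant $C'$. Let $y$ be the vector with entries
\[
w,\quad \frac w{w+iS_{\beta-\kappa_1}},\quad \frac{S_{(a+\kappa_1,\pm1)}}{w+iS_{(a+\kappa_1,\pm1)}},\quad
\frac{\Theta_{\alpha,j}}{1+i\Theta_{\alpha,j}},\quad y_0\pi_{\alpha,j},\quad y_0\pi_{\alpha,j}^p\qquad(\alpha\in\cI_\beta).
\]
It does not depend on $n$. It is an injective immersion on the Zariski open subset of $\C\times(\C^*)^3$ where the denominators do not vanish, since $w$, $\theta$ and $z$ can be recovered from it in turn. Let $V$ be the closure of its image. This is an algebraic variety of dimension $4$.

Let $\varrho$ be small and suppose that $|y(x)|<\varrho$. Then $|S_{(a+\kappa_1,\pm1)}|<|w|<|S_{\beta-\kappa_1}|$ and $b>0$. By \eqref{E:approx}, the point $(u,v,b)$ lies in a small conic neighbourhood of the closed cone
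\[
\{b\ge0,\ L_{\beta-\kappa_1}\le b\le L_{(a+\kappa_1,\pm1)}\}\subset\R^3 .
\]
Away from its vertex this cone lies in $\{u>0\}$, and it is described there by \eqref{E:polygon}. Hence $x\in X$ and $x\in\Pi_\beta(\kappa)$. It follows that $e^{-C\ell}\le|y_0|\le e^{-c\ell}$ and $|\pi_{\alpha,j}|\le e^{C\ell/p}$. By the choice of $p$, we get $x\in\Omega(\delta/2,b_0+1)$.

If moreover $|y_0|$ is bounded below, then $\ell$ is bounded, and $x$ stays in a compact set on which no denominator vanishes. So $y$ is an isomorphism from $\{|y|<\varrho\}$ onto $V\cap\{|y|<\varrho,\ y_0\ne0\}$. By Lemma~\ref{L:cond}, for large $n$ the remainders above are convergent power series in $y$.

Choose $\epsilon$ so that $p\epsilon$ is small. On $\Omega(\epsilon,b_1)\cap\Pi_\beta(\kappa_2)$, all entries of $y$ except $w$ are then at most $e^{-c\ell}$, because the inequalities \eqref{E:polygon} are strict there. For $b_1$ large this gives (i).

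Each entry of $y$ other than $w$ is a constant multiple of an entry of a tensor product of at most $p+1$ of the unit vectors \eqref{E:unit1}--\eqref{E:unit3}. So are $1$ and the $\pi_{\alpha,j}$. We concatenate these products and divide by the square root of their number. This gives a unit vector $Y_\beta$, and $Y_\beta=O(e^{C\delta p\ell})=O(e^{C\ell})$ by Lemma~\ref{L:est}. Each $\Theta_{\alpha,j}$ is a power series in $y$. We truncate all the power series at degree $m-n$ in the entries other than $w$, and obtain (ii).
\end{proof}

We choose $Y_\beta$ and $\Lambda_\beta$ equivariantly under $\Gamma$, and write $\Omega_*=\Omega(\epsilon/2,b_1+1)$.

\subsection{The analytic set of pairs}
For an integer $d$, let $F$ be the vector with entries $z$, $w$, $wg_j$ and $wg_jf_l^{d-1}$, where $g_j$ and $f_l$ run through the entries of $g$ and $f$.

\begin{lem}\label{L:series}
For $n$ large there are integers $d$ and $m_0$ with the following property. Let $E$ be a $\Gamma$-invariant holomorphic function on the pairs of points of $\Omega_*$, with $E=O(e^{-m_0\ell})$. Then there is a convergent power series $E_0$ such that
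\[
E(x,x')=w\,E_0\big(F(x),\overline{F(x')}\big)
\]
whenever $F(x)$ and $F(x')$ are small enough.
\end{lem}

\begin{proof}
Let $\cP=\{x\in\Omega_*\colon|F|<\varrho\}$ with $\varrho$ small, so that $b$ and $\ell$ are large on $\cP$.

\emph{Step 1: $F$ is an injective immersion of $\cP/\Gamma$.} Let $x\in\cP$ and choose $\alpha$ with $x\in W_\alpha$. On a polydisc of radius $e^{-C\ell}$ about $x$ we have $|\Theta_{\alpha,j}\pi_{\alpha,1}^n|\ge e^{-(C+C\delta n)\ell}$. Since $\delta$ is small and $n$ is large, \eqref{E:per} gives
\begin{equation}\label{E:g}
g_{\alpha,j}=\Theta_{\alpha,j}\pi_{\alpha,1}^n\big(1+O(e^{-cn\ell})\big)
\end{equation}
there. Hence $g_{\alpha,j}/g_{\alpha,0}=\theta_{\alpha,j}+O(e^{-cn\ell})$ for $j=1,2$. By Cauchy's estimates, $F$ is an injective immersion on a concentric polydisc, again of radius $e^{-C\ell}$ for a larger $C$.

Suppose that $F(\tilde x)=F(x)$. By symmetry we may assume $\ell(\tilde x)\ge\ell(x)$, so that the error in \eqref{E:per} at $\tilde x$ is also $O(e^{-cn\ell(x)})$. Then the sum in \eqref{E:per} does not vanish at $\tilde x$. After a translation by $\Gamma$ we have $\tilde x\in D_\alpha$, and only one term of the sum is nonzero. Taking ratios gives $\theta_\alpha(\tilde x)=\theta_\alpha(x)+O(e^{-cn\ell(x)})$. So $\tilde x$ lies in the smaller polydisc, and $\tilde x=x$.

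\emph{Step 2: properness.} By \eqref{E:g}, $|wg|\ge e^{-Cn\ell}$ on $\cP$. Hence $|f_l|\le e^{Cn\ell/(d-1)}$ on $\cP$. Take $d$ large. Then \eqref{E:per} and Lemma~\ref{L:est}(iii) show that $\cP\subset\Omega(\epsilon/4,b_1+2)$ and that
\begin{equation}\label{E:wg}
e^{-Cn\ell}\le|wg|\le e^{-c\ell}\quad\text{on }\cP .
\end{equation}
In particular the closure of $\cP$ in $X$ lies in $\Omega_*$, by Lemma~\ref{L:est}(v).

Let $\cS^\circ$ be the manifold of pairs of points of $\cP$, modulo $\Gamma$. It has dimension $5$. Since $\Gamma$ acts freely on the values of $u$, Step 1 shows that $(F(x),\overline{F(x')})$ is an injective immersion of $\cS^\circ$ into a product $B$ of two balls of radius $\varrho$. Let $G$ be the polynomial map on $B$ which corresponds to $wg(x)\otimes\overline{w'g(x')}$. By \eqref{E:wg}, a lower bound for $|G|$ bounds $\ell$ and $\ell'$. By Lemma~\ref{L:est}(iv), it then confines the pair to a compact set modulo $\Gamma$. Thus $\cS^\circ$ is embedded as a closed submanifold of $B\setminus\{G=0\}$.

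\emph{Step 3: extension.} The boxes $\Pi_\beta(\kappa_2)$, $\beta\in\cJ$, cover $\Sigma$. By Lemma~\ref{L:est}(iv), finitely many products of two boxes cover all pairs modulo $\Gamma$. By Lemma~\ref{L:local}(i), $\cS^\circ$ is therefore contained in a finite union of bounded subanalytic sets of real dimension at most $10$. Such sets have finite $10$-dimensional measure \cite{KR}. Bishop's theorem \cite{Bi} says that a pure-dimensional analytic set of finite volume in the complement of an analytic set has analytic closure. So the closure $\cS$ of $\cS^\circ$ in $B$ is analytic. It contains the origin, since $F\to0$ along real points with $w\to0$. We now apply Lemma~\ref{L:cond} to $\cS$, $G$ and $E/w$, using $|w|\ge e^{-\ell}$ and $|G|\ge e^{-Cn\ell}$.
\end{proof}

From now on $n$, $d$ and $m_0$ are fixed.

\subsection{A partition of unity by Hermitian squares}
For $\beta\in\cJ$, $\chi_\beta$ now denotes the cut-off function of the box $\Pi_\beta(\kappa_2)$.

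\begin{lem}\label{L:partition}
For every $\nu\ge1$ there are rational vectors $\Phi_\beta$, $\beta\in\cJ$, with entries homogeneous in $z$ and with $\Phi_{\beta+\lambda}=\Phi_\beta\circ T$, such that the following hold in $\Omega(\delta,b_0)$.
\begin{enumerate}[(i)]
\item $\Phi_\beta=O(e^{C\delta\nu\ell})$ on $\Pi_\beta(\kappa_2)$, and $\Phi_\beta=O(e^{-c\nu\ell})$ on $\Pi_\beta(\kappa_2)\setminus\Pi_\beta(\kappa_2/2)$.
\item On pairs, $\sum_{\beta\in\cJ}\pol{\chi_\beta\Phi_\beta}=1+O(e^{-c\nu\ell})$.
\end{enumerate}
\end{lem}

\begin{proof}
Take the $2\nu$-th tensor power of the unit vector \eqref{E:unit1} with index $\beta$. Let $A_\beta$ consist of the entries in which the first component occurs at least $\nu$ times, and let $B_\beta$ consist of the others. Then $\pol{A_\beta}+\pol{B_\beta}=1$.

Write $a_\beta$ for the first coordinate of $\beta$, and call a quantity negligible if it is $O(e^{-c\nu\ell})$. The set $|t-a_\beta|\le1$ misses $R_\beta$. By Lemma~\ref{L:est}(i) and (ii), $A_\beta$ and $B_\beta$ are $O(e^{C\delta\nu\ell})$ on this set, $A_\beta$ is negligible where $d_\beta\le-\kappa_3/2$, and $B_\beta$ is negligible where $d_\beta\ge\kappa_3$. Order $\cJ$ lexicographically and put
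\[
\Phi_\beta=B_\beta\otimes\bigotimes_{\gamma>\beta,\ a_\gamma\le a_\beta+1/4}A_\gamma .
\]
The number of factors is independent of $\delta$. So, where $|t-a_\beta|\le1/4$, the product is $O(e^{C\delta\nu\ell})$, and it is negligible as soon as one factor is. If $t\ge a_\beta+2\kappa_3$, then by \eqref{E:d} one of the two factors with $a_\gamma=a_\beta+\kappa_3$ is negligible. The set $\{d_\beta\le\kappa_3,\ t\le a_\beta+2\kappa_3\}$ lies in $\Pi_\beta(3\kappa_3)$, again by \eqref{E:d}. Hence $\Phi_\beta$ is negligible on $\{|t-a_\beta|\le1/4\}\setminus\Pi_\beta(\kappa_2/2)$. This proves (i).

Given a pair $(x,x')$, let $J=\{\beta\in\cJ\colon|a_\beta-t|\le1/8\}$. This set contains every $\beta$ with $\chi_\beta(x)\neq0$. By Lemma~\ref{L:est}(iv), the estimates above hold at both points. Telescoping gives
\[
\sum_{\beta\in J}\pol{B_\beta}\prod_{\gamma\in J,\ \gamma>\beta}\pol{A_\gamma}+\prod_{\gamma\in J}\pol{A_\gamma}=1 .
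\]
The last product is negligible. The term with index $\beta$ differs from $\pol{\Phi_\beta}$ only by factors $1-\pol{B_\gamma}$ with $a_\gamma>t+1/8$, and for these $\pol{B_\gamma}$ is negligible. Finally, $\Phi_\beta$ is negligible wherever $\chi_\beta\ne1$, so inserting the cut-off functions changes the sum negligibly.
\end{proof}

\subsection{Proof of Proposition \ref{P:basic}}
Let $m$ be large and let $\nu=C_1m$, where $C_1$ is a large constant independent of $\delta$. By Lemmas~\ref{L:local} and~\ref{L:partition}, $\Phi_\beta\otimes Y_\beta^{\otimes m}=O(e^{(Cm-c\nu)\ell})$ on $\Pi_\beta(\kappa_2)\setminus\Pi_\beta(\kappa_2/2)$. We can therefore apply Lemma~\ref{L:dbar} on $\Omega(\epsilon,b_1)$ to each entry, and define
\[
\Xi_\beta=[\Phi_\beta\otimes Y_\beta^{\otimes m}],\qquad\beta\in\cJ/\Gamma .
\]
Let $\tau$ be a number with $\tau\ge1+\sup\|\Lambda_\beta\|^2$ for all $\beta$. On pairs in $\Omega_*$ put
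\[
E=\pol U+\sum_{\beta\in\cJ/\Gamma}\Big\langle\big(I\otimes(\tau-\Lambda_\beta(w')^*\Lambda_\beta(w))\big)\Xi_\beta(x),\ \Xi_\beta(x')\Big\rangle-\tau ,
\]
where $\langle\cdot,\cdot\rangle$ is the standard Hermitian product. This function is holomorphic and $\Gamma$-invariant.

We insert \eqref{E:per}. By Lemma~\ref{L:est}(iv), there are no cross terms between distinct translates. Since $Y_\beta$ is a unit vector,
\[
E=\pol U+\sum_{\beta\in\cJ}\pol{\chi_\beta\Phi_\beta}\big(\tau-\pol{\Lambda_\beta Y_\beta^{\otimes m}}\big)-\tau+O\big(e^{(Cm+C\delta\nu-c\nu)\ell}\big).
\]
By Lemma~\ref{L:local}(ii), replacing $\Lambda_\beta Y_\beta^{\otimes m}$ by $U$ produces an error $O(e^{(C\delta\nu+Cn-cm)\ell})$. By Lemma~\ref{L:partition}(ii), what remains is $O(e^{(Cn-c\nu)\ell})$. The constant $C_1$ does not depend on $\delta$, so we may assume that $C_1\delta$ is small. Then $E=O(e^{-cm\ell})$ for large $m$. Fix $m$ with $cm\ge m_0$, so that Lemma~\ref{L:series} applies to $E$.

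Now fix a real $\theta$ with $u=1$ and $v=0$. Then $r=0$, $\ell=b$ and $t=\log b$. At real points $U$ is bounded, so $F\to0$ as $w\to0$. Taking $x'=x$ we obtain, for $\imag w=|z|^2$ and small $w\neq0$,
\begin{equation}\label{E:realid}
|U|^2+\langle Q(w)\Xi,\Xi\rangle=\tau+w\,E_0(F,\bar F).
\end{equation}
Here $\Xi=(\Xi_\beta)$, and $Q(w)\ge I$ is a real-analytic Hermitian matrix. In particular $\Xi$ is bounded. Put $\Psi=(1,U,\Xi)$, with $\Psi_1=f_{\alpha,1}$ for some $\alpha$, and put
\[
\|\Psi\|^2=\big(|\Psi_0|^2+|U|^2+\langle Q(0)\Xi,\Xi\rangle\big)/(1+\tau).
\]
Every entry of $F$ is either $z$ or an entry of $w\Psi^{\otimes d}$, and $Q(w)-Q(0)$ lies in the ideal $(w,\bar w)$. So \eqref{E:realid} gives (iii).

The entries of $\Psi$ are homogeneous in $z$ and are bounded on $\Omega_*$ by a power of $e^\ell$. For small $w\ne0$ with $\imag w\ge0$, the point $(0,w,\theta)$ lies in $\Omega(\epsilon/4,b_1+2)$. So the polydisc of radius $|w|^C$ about it lies in $\Omega_*$, and Cauchy's estimates give (i).

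Along a path tending to $w=0$, the coordinate $t$ tends continuously to $\infty$. At points with $t\equiv a+\lambda/4$ modulo $\Gamma$, the corresponding translate of $P_\alpha$ tends to $i$, because $d_\alpha<0<d_\ha$ at $(a+\lambda/4,0)$. So $\psi_1\to i^{-n}$ along these points. At points between the translates of $D_\alpha$, we have $\psi_1\to0$. This proves (ii).\qed

\section{Proof of Theorems \ref{T:local} and \ref{T:global}}\label{S:proofs}

\subsection{A positive definite relation}
Let $\Psi$, $A$ and $d$ be as in Proposition~\ref{P:basic}, and let $K=2Ak+2$. Define symmetric tensors
\[
h_j=w^j\Psi^{\otimes dj},\qquad K\le j<2K,
\]
and let $h=(h_K,\dots,h_{2K-1})$. We use the same letters for the coordinates of the space in which $h$ takes its values. On $\imag w=|z|^2$ we have, with the induced tensor norms,
\begin{equation}\label{E:hj}
\|h_j\|^2-|w|^{2j}=|w|^{2j}\big(\|\Psi\|^2-1\big)\sum_{q=0}^{dj-1}\|\Psi\|^{2q}.
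\end{equation}
We substitute \eqref{E:basic} for $\|\Psi\|^2-1$. The right hand side becomes a series of monomials
\[
z^pw^l\Psi^\gamma\ \overline{z^{p'}w^{l'}\Psi^{\gamma'}},\qquad l,l'\ge j,\quad l+l'>2j,\quad|\gamma|\le dl,\quad|\gamma'|\le dl' .
\]
The sum of the absolute values of the coefficients with $p+l+p'+l'=\nu$ grows at most geometrically in $\nu$.

Since $\Psi_0=1$, each $w^l\Psi^\gamma$ is a product of $\lfloor l/K\rfloor$ entries of $h$. Choose one such factorization for each. The monomial above then becomes a monomial in $z,h,\bar z,\bar h$ of degree at least $\max(2,\nu/2K)$. So the right hand side of \eqref{E:hj} is a convergent power series in these variables, which we may replace by its real part. Its quadratic terms pair $h_l$ with $\bar h_{l'}$, where $l,l'\ge j$ and $(l,l')\ne(j,j)$.

Thus \eqref{E:hj} is a real-analytic relation between $z$, $w$ and $h$. Its quadratic part is a Hermitian form $q_j(h_j,\dots,h_{2K-1})$ with $q_j(h_j,0,\dots,0)=\|h_j\|^2$. If $q$ is positive definite in $(h_{j+1},\dots,h_{2K-1})$, then the sum of $q_j$ and a large multiple of $q$ is positive definite in $(h_j,\dots,h_{2K-1})$. By descending induction, a linear combination of the relations has the form
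\begin{equation}\label{E:rho0}
\rho_0(z,w,h)=0,\qquad \rho_0=q(h)+O\big(|(z,w,h)|^3\big),
\end{equation}
where $\rho_0$ is real-valued and real-analytic, and $q$ is a positive definite Hermitian form.

Each scalar entry of $h$ has the form $h_\iota=z^{e_\iota}\eta_\iota(w)$. The graph of $h$ is therefore invariant under the circle action with weights $1$, $0$ and $e_\iota$ on $z$, $w$ and $h_\iota$. By averaging, we may assume that $\rho_0$ is invariant too.

\subsection{Proof of Theorem \ref{T:local}}
In normal coordinates $(z,w)\in\C^{N-1}\times\C$ at $p_0$ (see \cite{BER}), we can write $M$ as
\[
\imag w=\langle\mathsf az,z\rangle ,
\]
where $\mathsf a=\mathsf a(z,w)$ is a real-analytic Hermitian matrix with $\mathsf a(0)=I$. Near $0$, the function $w$ vanishes on $M$ only at $0$. Define
\[
\tilde h_\iota=z^{\otimes e_\iota}\eta_\iota(w)\in\operatorname{Sym}^{e_\iota}\C^{N-1},\qquad H=(z,w,\tilde h).
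\]
By Proposition~\ref{P:basic}(i), $H$ is holomorphic near $M\setminus\{0\}$.

\emph{The target.} Each monomial of $\rho_0$ is a monomial in $w,\bar w$ times an expression
\[
z^ph_{\iota_1}\cdots h_{\iota_l}\ \overline{z^{p'}h_{\iota'_1}\cdots h_{\iota'_{l'}}},
\]
in which both factors have the same weight $\omega$ under the circle action. Replace this expression by
\[
\big\langle\mathsf a^{\otimes\omega}\big(z^{\otimes p}\otimes\tilde h_{\iota_1}\otimes\dots\otimes\tilde h_{\iota_l}\big),\ z^{\otimes p'}\otimes\tilde h_{\iota'_1}\otimes\dots\otimes\tilde h_{\iota'_{l'}}\big\rangle ,
\]
with the $\tilde h_\iota$ regarded as independent variables. The weight $\omega$ is at most a fixed multiple of the degree. So we obtain a convergent real-valued series $\tilde\rho_0(z,w,\tilde h)$, whose quadratic part is a positive definite Hermitian form in $\tilde h$.

On $H(M)$ the new expression equals $(\imag w)^\omega\prod\eta_{\iota}(w)\prod\overline{\eta_{\iota'}(w)}$. This is the value of the old expression at the point $(\sqrt{\imag w},w)\in\C^2$. By \eqref{E:rho0}, $\tilde\rho_0\circ H=0$ on $M$. Hence $H$ maps $M$ into
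\[
M'=\{\imag w=\langle\mathsf az,z\rangle+\tilde\rho_0(z,w,\tilde h)\},
\]
which is a real-analytic strictly pseudoconvex hypersurface near $0$. Since $\Psi$ and $d$ do not depend on $k$ or $M$, the dimension $N'$ is bounded by a polynomial in $k$ which depends only on $N$.

\emph{Smoothness.} On the closed side $\imag w\ge\langle\mathsf az,z\rangle$ we have $|z|^2\le2\imag w$. So the tensors $z^{\otimes e_j}\psi_j(w)$ are bounded there, by Proposition~\ref{P:basic}(iii). Their derivatives of order $q\ge1$ are $O(|w|^{-2Aq})$, by Proposition~\ref{P:basic}(i). Each $\tilde h_\iota$ is a product of such tensors and a power $w^j$ with $j\ge K$. By Leibniz's rule, its derivatives of order $q\le k$ are $O(|w|^{K-2Aq})=O(|w|^2)$. So $H$ is of class $C^k$ up to $M$. It is an embedding because it is a graph.

\emph{The singularity.} One component of $H$ is $w^K\psi_1(w)$. On the curve $\{z=0,\ w\in\R\}\subset M$ this component is $O(|w|^K)$. If it were of class $C^K$, Taylor's formula would show that $\psi_1(w)$ has a limit as $w\to0$ along the curve. This contradicts Proposition~\ref{P:basic}(ii).\qed

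\subsection{Proof of Theorem \ref{T:global}}
Let $\tilde h$ and $\tilde\rho_0$ be the functions just constructed for the hypersurface $\imag w=|\tilde z|^2$ in $\C^{N}\times\C$. For small $R>0$ and $(z,w)\in\C^{N-1}\times\C$, put $\tilde z=(z,w/\sqrt{2R})$. The ellipsoid $B_R=\{|\tilde z|^2<\imag w\}\subset\CN$ is affinely equivalent to $\mathbb B^N$. On its closure $|w|\le2R$ and $|\tilde z|^2\le2R$, and $w$ vanishes only at the boundary point $0$. Hence
\[
H(z,w)=\big(z,w,\tilde h(\tilde z,w)\big)
\]
is of class $C^k$ on $\overline{B_R}$ and holomorphic near $\overline{B_R}\setminus\{0\}$. It is not $C^\infty$ at $0$, by the preceding argument applied to the circle $\partial B_R\cap\{z=0\}$. The function
\[
\rho'=|\tilde z|^2-\imag w+\tilde\rho_0(\tilde z,w,\tilde h)
\]
vanishes on $H(\partial B_R)$.

After a linear change of $\tilde h$, the quadratic part of $\tilde\rho_0$ is $|\tilde h|^2$. Introduce affine coordinates $Z'=(Z_1',Z_2',Z_3')$ in the target by
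\[
z=\sqrt{R/2}\,Z_1',\qquad w=iR(1-Z_2'),\qquad \tilde h=\sqrt{R/2}\,Z_3' .
\]
Then
\[
2\rho'/R=|Z'|^2-1+O(\sqrt R)
\]
on $|Z'|\le2$, with all derivatives. For small $R$, the set $\Omega'=\{|Z'|<2\colon\rho'<0\}$ is therefore a strictly convex domain with real-analytic boundary, and it tends to the unit ball as $R\to0$. Since $\tilde h=O(R^K)$ on $\overline{B_R}$, the map $H$ takes $\overline{B_R}$ into $\{|Z'|<2\}$. The function $\rho'\circ H$ is strictly plurisubharmonic in $B_R$ and vanishes on the boundary, so it is negative inside. Thus $H$ is a proper holomorphic embedding of $B_R$ into $\Omega'$.\qed

\end{document}
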